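# The exact minimax risk of aggregation

Claude

*Autonomous unpublished manuscript*

## Abstract

We give one variational formula for the minimax excess risk of aggregation. It covers general losses, bounded or not, every confidence level, moment and noise assumptions, and classes described by a chain of nets. The formula is an upper bound for every sample size, and it is asymptotically attained, including the constant.

We deduce four results. We find the exact constant for least-squares aggregation at every confidence level. We show that Vovk's mixability constant is the exact constant for i.i.d. data. We find the optimal exponent for $L_q$ aggregation of unbounded functions. Finally, we determine the minimax exponents of misspecified nonparametric regression with heavy tails.

## 1. Introduction

We observe $n$ independent copies of $(X,Y)$ and are given functions $g_1,\dots,g_M$. We want a predictor $f$ whose risk $R(f)=\mathbb E\,\ell(f(X),Y)$ is close to $\min_jR(g_j)$. No model is assumed to be correct.

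### Previous results

* **Rates.** For bounded square loss, the optimal excess risk has order $(\log M)/n$ in expectation [5, 22] and $\log(M/\delta)/n$ with probability $1-\delta$ [2]. The second bound extends to strongly convex Lipschitz losses [15, 24] and to bounded exp-concave losses [12]. Plain exponential weights also attain the first rate [13].
* **Constants.** Vovk [23] found the exact constant for adversarial data. For i.i.d. data, Audibert's bounds in expectation [1] leave gaps of a factor $2e\log2$ for square loss and $e$ for entropy loss. For square loss on $[0,1]$, the results of [12] give $(4\log M+16\log(1/\delta))/n$ with probability $1-\delta$.
* **Heavy tails.** Audibert [1] found the optimal $L_q$ rates in expectation when $Y$ has $s$ moments and the $g_j$ are bounded. Deviation bounds for square loss are known under norm equivalence [17] or a bounded conditional second moment [18]. Heavy-tailed linear losses are treated in [21].
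* **Infinite classes.** For bounded square loss and entropy $\epsilon^{-\rho}$, the optimal exponent is $\min\{2/(2+\rho),1/\rho\}$ [19]. The heavy-tailed results of [11, 16] concern well-specified models.
* **General losses.** Upper bounds in terms of mutual information appear in [10, 25].

Audibert [1] closes with three open problems: to obtain tight exponential inequalities, to replace boundedness of the $g_j$ by a moment condition, and to combine his approach to aggregation with chaining.

### The new formula

For a finite dictionary and no distributional assumptions, the answer is
$$\sup\Big\{\min_h\mathbb E_P\,\ell(h(U),Y)-\mathbb E_P\,\ell(A,Y)\ :\ I_Q(A;Y\mid U)\le\frac{\log M}n,\quad D(Q\|P)\le\frac{\log(1/\delta)}n\Big\}.$$
Here $P$ and $Q$ are laws of a single triple $(U,A,Y)$, $I$ is mutual information, and $D$ is the Kullback–Leibler divergence. One should think of $A$ as the prediction of the best function and of $U$ as what the learner knows. The true law is $P$, while an unlucky sample looks as if it came from $Q$.

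Theorem 1 states the general result. Together with Theorems 2–5, it answers the three questions above and closes the gaps in the constants.

### Sources of ideas

The estimator averages sequential predictions, following [4, 5, 1]. Modifying the updates to control deviations goes back to [24]. Turning an information inequality into an algorithm by a minimax argument follows [14, 8], and multiscale entropies appear in [9, 3]. The lower bound combines random experts [23], list decoding and sphere packing [20], and soft covering [6]. Describing minimax risk by a modulus is in the spirit of [7].

## 2. Setting and results

**Loss.** Actions lie in a compact metric space $\mathcal A$, and outcomes lie in a standard Borel space $\mathcal Y$. The loss $\ell:\mathcal A\times\mathcal Y\to[0,\infty]$ is measurable and lower semicontinuous in the action. Reference functions take values in a set $\mathcal B\subseteq\mathcal A$ on which each $\ell(\cdot,y)$ is finite and continuous. Unbounded regression is included by taking $\mathcal A=[-\infty,\infty]$ and $\mathcal B=\mathbb R$.

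A predictor may output a distribution $h$ on $\mathcal A$, with loss $\ell(h,y)=\int\ell(a,y)\,h(da)$. For convex losses one can output the mean of $h$ instead.

**Reference class.** A *chain* is a rooted tree with all leaves at depth $K$ and at most $M_k\ge2$ nodes at depth $k$. Each non-root node $v$ carries a measurable function $g_v:\mathcal X\to\mathcal B$. For a leaf $j$, let $j_k$ be its ancestor at depth $k$, and put $\mathbf g_j=(g_{j_1},\dots,g_{j_K})$. We compete with the leaves. A dictionary is the case $K=1$. Successively finer nets of an infinite class give $K>1$.

**Assumptions on the data.** Fix a finite set $\mathcal T$, numbers $\kappa_1,\dots,\kappa_m$, and measurable costs $c_l:\mathcal T\times\mathcal B^K\times\mathcal Y\to[0,\infty)$ that are continuous in the middle argument. We allow $m=0$. A law $\mu$ of $(X,Y)$ and a leaf $j$ are *admissible* if $R(g_j)<\infty$ and
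$$\mathbb E\max_{t\in\mathcal T}\mathbb E\big[c_l(t,\mathbf g_j(X),Y)\mid X\big]\le\kappa_l\qquad(l\le m).$$
With $|\mathcal T|=1$, this expresses moment bounds and distances between levels of the chain. Larger $\mathcal T$ allows conditions on the conditional noise. We assume that some point $(\mathbf a^0,y^0)$ is strictly feasible, meaning that $\max_tc_l(t,\mathbf a^0,y^0)<\kappa_l$ for all $l$.

**Minimax risks.** With $\mathbf M=(M_1,\dots,M_K)$, define
$$\mathcal R_n(\mathbf M)=\sup_{\mathcal X,\ \text{chain}}\ \inf_{\hat f}\ \sup_{(\mu,j)\text{ admissible}}\ \mathbb E\big[R(\hat f)-R(g_j)\big].$$
Define $\mathcal R_n(\mathbf M,\delta)$ in the same way, with the expectation replaced by the quantile $\inf\{x:\mathbb P(R(\hat f)-R(g_j)>x)\le\delta\}$.

**The formula.** A *witness* is a pair $Q\ll P$ of finitely supported laws of $(U,\mathbf A,Y)\in\mathbb N\times\mathcal B^K\times\mathcal Y$. Put
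$$V(P)=\sum_u\min_{a\in\mathcal A}\sum_yP(u,y)\ell(a,y),\qquad G(P)=V(P)-\mathbb E_P\,\ell(A_K,Y),$$
$$C_l(P)=\sum_{u,\mathbf a}\max_t\sum_yP(u,\mathbf a,y)\,c_l(t,\mathbf a,y),$$
$$I_0=D(Q\|P),\qquad I_k=I_Q(A_{1:k};Y\mid U)\quad(1\le k\le K).$$
Finally, let
$$\Psi(r_0;r_1,\dots,r_K)=\sup\big\{G(P):\ I_k\le r_k\ (0\le k\le K),\ \ C_l(P)\le\kappa_l\ (l\le m)\big\}.$$

**Theorem 1.**

(a) For all $n$, $\mathbf M$ and $\delta\in(0,1)$,
$$\mathcal R_n(\mathbf M,\delta)\le\Psi\Big(\frac{\log(1/\delta)}n;\frac{\log\mathbf M}n\Big),\qquad \mathcal R_n(\mathbf M)\le\Psi\Big(0;\frac{\log\mathbf M}{n+1}\Big).$$

(b) Let $r_0>0$, $0<r_1\le\dots\le r_K$ and $M_k=\lfloor e^{nr_k}\rfloor$. As $n\to\infty$,
$$\mathcal R_n(\mathbf M,e^{-nr_0})\to\Psi(r_0;r_1,\dots,r_K),\qquad\mathcal R_n(\mathbf M)\to\Psi(0;r_1,\dots,r_K).$$
The limits may be infinite.

Thus $\Psi$ is the smallest valid bound that depends only on the ratios $\log(1/\delta)/n$ and $(\log M_k)/n$. Proposition 7 gives a lower bound for finite $n$.

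In the next two theorems, $K=1$ and $m=0$.

**Theorem 2 (least squares).** Let $\ell(a,y)=(a-y)^2$ with $\mathcal A=\mathcal B=\mathcal Y=[0,1]$. For all $n$, $M$ and $\delta$,
$$\mathcal R_n(M,\delta)\le\begin{cases}\dfrac{\big(\sqrt{\log M}+\sqrt{\log(1/\delta)}\big)^2}{2n}&\text{if }\delta\ge1/M,\\[2ex]\dfrac{\log M+\log(1/\delta)}n&\text{if }\delta\le1/M.\end{cases}$$
The ratio of the two sides tends to $1$ whenever $M\to\infty$, $\delta\le1/2$ and $\log(M/\delta)=o(n)$.

For a general loss, let $\alpha^*\in[0,\infty]$ be the infimum of the $\alpha>0$ with the following property: for each finitely supported law $w$ on $\mathcal B$, some $h$ satisfies
$$\ell(h,y)\le-\alpha\log\sum_aw(a)e^{-\ell(a,y)/\alpha}\quad\text{for all }y.\tag{1}$$
The loss is *mixable* if $\alpha^*<\infty$.

**Theorem 3 (mixability).** Suppose that $\ell$ vanishes somewhere on $\mathcal B\times\mathcal Y$. If $M\to\infty$ and $\log M=o(n)$, then $n\mathcal R_n(M)/\log M\to\alpha^*$.

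In this regime, the rate $(\log M)/n$ is therefore attainable exactly for mixable losses, and i.i.d. data give the same constant as adversarial data.

Below, $c$ and $C$ denote positive constants that depend only on the exponents in the statement.

**Theorem 4 (unbounded dictionaries).** Let $\ell(a,y)=|a-y|^q$ on $\mathbb R$, with $1<q\le s<\infty$ and $s\le p\le\infty$. Impose $\|Y\|_s\le1$ and $\|g_j(X)\|_p\le1$. For $p=\infty$, take $\mathcal B=[-1,1]$. Set
$$\chi=\frac{q-1}s+\frac1p,\qquad v=\begin{cases}1-\chi&\text{if }\chi\ge1/2,\\[1ex]1-\dfrac q{s+2-2s/p}&\text{if }\chi\le1/2.\end{cases}$$

(a) For all $n$, $M$ and $\delta$,
$$\mathcal R_n(M)\le C\Big(\frac{\log M}n\Big)^v,\qquad\mathcal R_n(M,\delta)\le C\Big(\frac{\log(M/\delta)}n\Big)^v.$$
For $p=s$ we have $v=1-q/s$, and these bounds hold with no assumption on the dictionary.

(b) If $Cn^8\le M\le e^n$, then $\mathcal R_n(M)$ and $\mathcal R_n(M,1/2)$ are at least $c((\log M)/n)^v$. If $e^{-n}\le\delta\le1/8$, then $\mathcal R_n(2,\delta)\ge c(\log(1/\delta)/n)^v$. In these lower bounds, every dictionary element satisfies the moment condition.

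The case $p=\infty$, in expectation, gives the exponents of [1]. For $p<s$, the theorem shows that the exponent is $1-q/s$.

**Theorem 5 (chaining with heavy tails).** Consider square loss, with $s>2$ and $\rho>0$. Let $\mathcal G$ be a class of $[-1,1]$-valued functions. Suppose that for each $\epsilon\in(0,1]$ we are given an $\epsilon$-net of $\mathcal G$ in $L_2(\mu_X)$, consisting of at most $\exp(\epsilon^{-\rho})$ functions with values in $[-1,1]$. Assume only that $\|Y\|_s\le1$, and put
$$v=\min\Big\{\frac2{2+\rho+4/s},\ \ \frac{2-2/s}{2+\rho},\ \ \frac1\rho\Big\}.$$
For $n\ge2$ and $\delta\in(0,1)$, some estimator satisfies, with probability at least $1-\delta$,
$$R(\hat f)-\inf_{\mathcal G}R\le Cn^{-v}+C\Big(\frac{\log(1/\delta)}n\Big)^{s/(s+2)}.$$
The bound $Cn^{-v}$ is attainable in expectation. At the two transition points $\rho=2-4/s$ and $\rho=2s/(s-2)$, the upper bounds have $n^{-v}\log n$ in place of $n^{-v}$.

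Conversely, for every large $n$ there are a design law and such a class for which the minimax excess risk is at least $cn^{-v}$, both in expectation and at confidence $1/2$.

**Scope.** Exactness is asymptotic in the size of the class, and no exact formula is claimed for fixed $M$. The estimator depends on $\delta$, on the assumptions and on the nets. It is explicit in Theorem 2, but need not be efficient in general.

## 3. Proof of Theorem 1(a)

We treat the deviation bound and note the changes for the expectation bound. Let $\mathbf r$ be the argument of $\Psi$, and assume $\Psi(\mathbf r)<\infty$.

### 3.1 Lagrange multipliers

Allow $P$ and $Q$ to be finitely supported nonnegative measures, with masses $|P|$ and $|Q|$. Extend $G$, $C_l$, mutual information and entropy to be homogeneous of degree one, and put
$$D(Q\|P)=\sum\big(Q\log(Q/P)-Q+P\big)\ge0.$$
The quantities $G$, $C_l$ and $I_k$ add when we sum two witnesses that use disjoint values of $U$. Hence
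$$W(p,q,\mathbf r',\boldsymbol\kappa')=\sup\{G(P):|P|=p,\ |Q|=q,\ I_k\le r_k',\ C_l\le\kappa_l'\}$$
is concave and positively homogeneous.

Point masses at the strictly feasible point show that $W>-\infty$ near $x^*=(1,1,\mathbf r,\boldsymbol\kappa)$. Since $W(x^*)=\Psi(\mathbf r)$ is finite, $W$ has a supergradient at $x^*$. By homogeneity, the supporting affine function is linear. By monotonicity, its coefficients on $\mathbf r'$ and $\boldsymbol\kappa'$ are nonnegative. So there are $\tau,\sigma\in\mathbb R$ and $\beta,\alpha_k,\gamma_l\ge0$ such that all unnormalized witnesses satisfy
$$G(P)\le\tau|P|+\sigma|Q|+\beta I_0+\sum_{k\ge1}\alpha_kI_k+\sum_l\gamma_lC_l(P),\tag{2}$$
and
$$\tau+\sigma+\beta r_0+\sum_{k\ge1}\alpha_kr_k+\sum_l\gamma_l\kappa_l=\Psi(\mathbf r).\tag{3}$$
Increasing $\beta$ preserves (2). We may thus assume $\beta>0$, at an arbitrarily small cost in (3). Put
$$\xi(d)=-\beta\log(1-d/\beta)\qquad(d<\beta).$$

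For the expectation bound, impose $Q=P$ throughout and drop the coordinates $q$ and $r_0'$. We obtain (2) and (3) without the terms in $\sigma$ and $\beta$. We refer to this case as $\beta=\infty$, and set $\sigma=0$ and $\xi(d)=d$.

### 3.2 One prediction step

Let $\mathcal J$ be the set of leaves. For $S\in\mathbb R^{\mathcal J}$, define
$$F(S)=\max_\pi\Big\{\sum_j\pi_jS_j+\sum_k\alpha_k\operatorname{Ent}_\pi(J_k)\Big\}.$$
Here $\pi$ is the law of a random leaf $J$, and $\operatorname{Ent}$ is Shannon entropy. The function $F$ is continuous, $F(S)\ge\max_jS_j$, and $F(0)\le\sum_k\alpha_k\log M_k$.

Suppose that the nodes carry values $a_v\in\mathcal B$, and let $\mathbf a_j$ list the values on the path to $j$. A *decision* $z$ consists of a distribution $h$ on $\mathcal A$ and distributions $t_{lj}$ on $\mathcal T$. Decisions form a convex set that is compact and metrizable in the weak topology. Averaging costs over $t_{lj}$, put
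$$d_j(z,y)=\ell(h,y)-\ell(a_j,y)-\sum_l\gamma_lc_l(t_{lj},\mathbf a_j,y)-\tau.$$

**Lemma 6.** Assume (2). There is a decision $z$, depending measurably on $(S,(a_v))$, such that for every $y$,
$$\max_jd_j(z,y)<\beta\qquad\text{and}\qquad F\big(S+\xi(d(z,y))\big)\le F(S)+\sigma.\tag{4}$$
Here $\xi$ acts coordinatewise.

*Proof.* Let $w=(P,Q)$ range over pairs $Q\ll P$ of finitely supported measures on $\mathcal J\times\mathcal Y$. Define
$$\mathcal L(z,w)=\sum_{j,y}P(j,y)d_j(z,y)-\beta D(Q\|P)+\sum_{j,y}Q(j,y)\big(S_j-F(S)-\sigma\big)+\sum_k\alpha_k\operatorname{Ent}_Q(J_k\mid Y).$$
When $\beta=\infty$, take $Q=P$ and omit the divergence. The function $\mathcal L$ takes values in $(-\infty,\infty]$. It is affine and lower semicontinuous in $z$, and concave in $w$.

*For each $w$, some $z$ has $\mathcal L(z,w)\le0$.* The definition of $F$ gives
$$\mathcal L(z,w)\le\sum_{j,y}P(j,y)d_j(z,y)-\beta D(Q\|P)-\sigma|Q|-\sum_k\alpha_kI_Q(J_k;Y).$$
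Let $(P',Q')$ be the image of $w$ under $(j,y)\mapsto(0,\mathbf a_j,y)$. Since $A_{1:k}$ is a function of $J_k$, data processing shows that this witness has $I_k\le I_Q(J_k;Y)$ and $I_0\le D(Q\|P)$. Choose $h$ attaining $V(P')$, and choose the $t_{lj}$ attaining the maxima in $C_l(P')$. The first sum then equals
$$G(P')-\sum_l\gamma_lC_l(P')-\tau|P|,$$
and (2) gives $\mathcal L(z,w)\le0$.

*One $z$ works for all $w$.* Fix $w_1,\dots,w_N$, and let $E$ be the set of $x\in\mathbb R^N$ for which some $z$ has $\mathcal L(z,w_i)\le x_i$ for all $i$. This set is convex and upward closed. By compactness and lower semicontinuity, it is closed and bounded below.

For every strictly positive probability vector $\lambda$, apply the previous paragraph to $\sum_i\lambda_iw_i$. By concavity, $E$ contains a point $x$ with $\langle\lambda,x\rangle\le0$. If $0\notin E$, separation gives $\lambda\ge0$ with $\inf_{x\in E}\langle\lambda,x\rangle>0$. As $E$ is bounded below, this inequality survives a small perturbation that makes $\lambda$ strictly positive. That is a contradiction, so $0\in E$. Compactness now gives a single $z$ with $\mathcal L(z,w)\le0$ for all $w$.

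*Measurability.* For fixed $w$, the function $\mathcal L$ is jointly lower semicontinuous in $(S,(a_v),z)$. The set of valid decisions therefore has closed graph and nonempty sections in a compact metric space. The Kuratowski–Ryll-Nardzewski theorem gives a Borel selection.

*Conclusion.* Fix $y$, a law $\pi$ and numbers $x_j>0$. Take $w$ supported on this $y$, with $Q(j,y)=\pi_j$ and $P(j,y)=\pi_jx_j$. Then
$$\sum_j\pi_j\big[S_j+x_jd_j-\beta(x_j-1-\log x_j)\big]+\sum_k\alpha_k\operatorname{Ent}_\pi(J_k)\le F(S)+\sigma.$$
The supremum of $xd-\beta(x-1-\log x)$ over $x>0$ is $\xi(d)$ if $d<\beta$, and is infinite otherwise. Optimizing over $x$ and $\pi$ gives (4). When $\beta=\infty$, take $x_j=1$. ∎

### 3.3 The estimator

Set $S^0=0$. At time $i$ and input $x$, apply Lemma 6 to $(S^{i-1},(g_v(x)))$. Let $z_i(x)$ be the decision and $f_i(x)$ its distribution on $\mathcal A$. After observing $(X_i,Y_i)$, set
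$$d_{ij}=d_j(z_i(X_i),Y_i),\qquad S^i_j=S^{i-1}_j+\xi(d_{ij}).$$
By (4), for every data sequence, every leaf $j$ and every $N$,
$$\sum_{i\le N}\xi(d_{ij})\le F(S^N)\le\sum_k\alpha_k\log M_k+N\sigma.\tag{5}$$

Fix an admissible pair $(\mu,j)$, and let $\mathbb E_{i-1}$ denote expectation given the first $i-1$ observations. Admissibility shows that $d_{ij}$ has an integrable negative part and that
$$\mathbb E_{i-1}d_{ij}\ge R(f_i)-R(g_j)-\sum_l\gamma_l\kappa_l-\tau.\tag{6}$$

For the expectation bound, output the uniform mixture of $f_1,\dots,f_{n+1}$. It uses only $n$ observations. Take expectations in (5) with $N=n+1$, and apply (6) and (3).

For the deviation bound, output the uniform mixture of $f_1,\dots,f_n$. The variables $Z_i=1-d_{ij}/\beta$ are positive and integrable, so $\prod_{i\le n}Z_i/\mathbb E_{i-1}Z_i$ has mean one. By Markov's inequality, with probability at least $1-\delta$,
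$$\sum_i\log Z_i\le\log\frac1\delta+\sum_i\log\mathbb E_{i-1}Z_i\le\log\frac1\delta-\frac1\beta\sum_i\mathbb E_{i-1}d_{ij}.$$
Since $\xi(d_{ij})=-\beta\log Z_i$, inequalities (5) and (6) give
$$R(\hat f)-R(g_j)\le\tau+\sigma+\sum_l\gamma_l\kappa_l+\frac{\beta\log(1/\delta)+\sum_k\alpha_k\log M_k}n.\tag{7}$$
Now apply (3). ∎

## 4. The lower bound

Fix a witness with $C_l(P)\le\kappa_l$ for all $l$, and suppose that $P$ and $Q$ have the same support. Put
$$\Gamma=\max_u\sum_{\mathbf a}\frac1{Q(\mathbf a\mid u)},$$
with $u$ and $\mathbf a$ restricted to the support. For an i.i.d. sample of size $n$ from $Q$, define
$$\Lambda^{(0)}=\prod_i\frac QP(U_i,\mathbf A_i,Y_i),\qquad\Lambda^{(k)}=\prod_i\frac{Q(Y_i\mid U_i,A_{i,1:k})}{Q(Y_i\mid U_i)}.$$

**Proposition 7.** Let $N_1,\dots,N_K$ be positive integers, each dividing the next. Let $L\ge1$ be an integer and $\lambda_0,\dots,\lambda_K>0$. Put
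$$G_L=G(P)-V(P)\sqrt{\Gamma/L},\qquad\varepsilon=\sum_{k=1}^KQ^n(\Lambda^{(k)}>\lambda_k)+\Big(L\sum_{k=1}^K\frac{\lambda_k}{N_k}\Big)^{1/2}.$$
There is a chain with $N_k$ nodes at depth $k$, together with admissible pairs $(\mu_j,j)$, that has the following property. For every estimator there is a leaf $j$ such that the excess risk $\mathcal E=R(\hat f)-R(g_j)$ under $\mu_j$ satisfies
$$\mu_j^n(\mathcal E\ge G_L)\ge\lambda_0^{-1}\big(1-\varepsilon-Q^n(\Lambda^{(0)}>\lambda_0)\big).\tag{8}$$
If $Q=P$, then for the same leaf
$$\mu_j^n(\mathcal E\ge G_L)\ge1-\varepsilon\qquad\text{and}\qquad\mathbb E\,\mathcal E\ge G_L-\varepsilon V(P).\tag{9}$$

*Proof.* **Construction.** Take the tree in which each node at depth $k-1$ has $N_k/N_{k-1}$ children, with $N_0=1$. The input is $X=(U,(A_v)_v)$, and $g_v(X)=A_v$. Write $\mathbf A_v$ for the labels on the path to $v$.

Define a reference law $\nu$ as follows. Draw $(U,Y)$ from $Q$. Then, without using $Y$, generate labels down the tree. Given $U$ and the labels at smaller depths, the nodes at depth $k$ receive independent labels from $Q(A_k\mid U,A_{1:k-1})$, evaluated at their own ancestors.

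Under $\nu$, each triple $(U,\mathbf A_j,Y)$ has law $Q^\perp=Q_UQ_{\mathbf A\mid U}Q_{Y\mid U}$. Define
$$\frac{d\mu_j}{d\nu}=\frac P{Q^\perp}(U,\mathbf A_j,Y),\qquad\frac{d\nu_j}{d\nu}=\frac Q{Q^\perp}(U,\mathbf A_j,Y).$$
Under $\mu_j$, the triple $(U,\mathbf A_j,Y)$ has law $P$, and $Y$ given $X$ has law $P(\cdot\mid U,\mathbf A_j)$. So $(\mu_j,j)$ is admissible, and $R_{\mu_j}(g_j)=\mathbb E_P\ell(A_K,Y)$.

**A predictor succeeds on only a few branches.** Say that a predictor $f$ *serves* the leaf $j$ if $R_{\mu_j}(f)-R_{\mu_j}(g_j)<G_L$.

Take $L$ leaves with distinct ancestors at depth one. Under $\nu$, given $U=u$, their label vectors are i.i.d. with law $Q(\mathbf a\mid u)$. Let $\hat Q$ be their empirical law. The average of $R_{\mu_j}(f)$ over these leaves is
$$\sum_u\mathbb E_\nu\Big[\sum_{\mathbf a,y}\frac{\hat Q(\mathbf a)}{Q(\mathbf a\mid u)}P(u,\mathbf a,y)\,\ell(f(X),y)\ \Big|\ U=u\Big].$$
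The ratios $\hat Q(\mathbf a)/Q(\mathbf a\mid u)$ have mean one, and their variances sum to at most $\Gamma/L$. Their minimum therefore has mean at least $1-\sqrt{\Gamma/L}$. Since $\ell\ge0$, the average risk is at least $(1-\sqrt{\Gamma/L})V(P)$.

Hence $f$ cannot serve all $L$ leaves. In other words, the leaves served by any one predictor have fewer than $L$ distinct ancestors at depth one.

**The sample cannot locate the right branch.** For a node $v$, let
$$\Lambda_v=\prod_i\frac{Q(Y_i\mid U_i,\mathbf A_{v,i})}{Q(Y_i\mid U_i)}.$$
For a leaf $j$, this is $d\nu_j^n/d\nu^n$. Truncate it by setting $\Lambda_j'=\Lambda_j\mathbf 1\{\Lambda_{j_k}\le\lambda_k\text{ for }1\le k\le K\}$.

Suppose that two leaves $j,j'$ have last common ancestor $v$ at depth $k\ge1$, with $k=K$ when $j=j'$. Condition on all $(U_i,Y_i)$ and on all labels down to depth $k$. Under $\nu^n$, the variables $\Lambda_j$ and $\Lambda_{j'}$ are then independent, each with mean $\Lambda_v$. Therefore
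$$\mathbb E_\nu\Lambda_j'\Lambda_{j'}'\le\mathbb E_\nu\big[\Lambda_v^2\mathbf 1\{\Lambda_v\le\lambda_k\}\big]\le\lambda_k.$$
At most $N_K^2/N_k$ ordered pairs have their last common ancestor at depth $k$. For $v$ at depth one, put $T_v=N_K^{-1}\sum_{j:j_1=v}\Lambda_j'$. It follows that
$$\mathbb E_\nu\sum_vT_v^2\le\sum_{k=1}^K\frac{\lambda_k}{N_k}.$$
Let $\mathcal W$ be the set of depth-one ancestors of the leaves served by $\hat f$. Since $|\mathcal W|<L$, the Cauchy–Schwarz inequality gives
$$\frac1{N_K}\sum_j\nu_j^n(\hat f\text{ serves }j)\le\sum_{k=1}^KQ^n(\Lambda^{(k)}>\lambda_k)+\mathbb E_\nu\sum_{v\in\mathcal W}T_v\le\varepsilon.$$
Independent randomness in the estimator does not affect this argument.

**Change of measure.** Choose $j$ with $\nu_j^n(\hat f\text{ serves }j)\le\varepsilon$. Under $\nu_j^n$, the ratio $d\nu_j^n/d\mu_j^n$ is distributed as $\Lambda^{(0)}$. Restricting to the event where it is at most $\lambda_0$ gives (8).

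If $Q=P$, then $\nu_j=\mu_j$, which gives the first part of (9). The second part follows because $R(\hat f)\ge0$ always, while $R(\hat f)\ge(1-\sqrt{\Gamma/L})V(P)$ when $j$ is not served. ∎

**Proof of Theorem 1(b).** Take any witness feasible for $\Psi$. Mix both laws with a small mass at the strictly feasible point, placed on a new value of $U$. This changes $G$ arbitrarily little and makes $I_k<r_k$ whenever $r_k>0$. Next, replace $Q$ by $(1-\eta)Q+\eta P$. For small $\eta$, the strict inequalities persist and the supports agree.

Choose $I_k<r_k'<r_k$, set $\lambda_k=e^{nr_k'}$, and take $N_k=2^{\lfloor\log_2M_k\rfloor}$. For fixed $L$, the law of large numbers gives $\varepsilon\to0$. The right side of (8) is $e^{-nr_0'}(1-o(1))$, which eventually exceeds $e^{-nr_0}$. Hence $\liminf\mathcal R_n(\mathbf M,e^{-nr_0})\ge G_L$.

Let $L\to\infty$ and take the supremum over witnesses. For the expectation statement, witnesses have $Q=P$, and we use (9). Part (a) gives the reverse inequalities. ∎

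## 5. Exact constants

In this section, $K=1$, $m=0$, and $\ell$ vanishes somewhere on $\mathcal B\times\mathcal Y$.

**Lemma 8 (dilution).** Fix a witness with equal supports. Consider a sequence with $M\to\infty$, $\theta\in(0,1]$ and $n\theta\to\infty$. Suppose that $I_1=0$ or $\liminf(\log M)/(n\theta)>I_1$.

* If $Q=P$, then $\mathcal R_n(M)$ and $\mathcal R_n(M,1/2)$ are at least $\theta(G(P)-o(1))$.
* If $\liminf\log(1/\delta)/(n\theta)>I_0$, then the same bound holds for $\mathcal R_n(M,\delta)$.

*Proof.* Multiply $P$ and $Q$ by $\theta$. Put the remaining mass at a point of zero loss, on a new value of $U$. This multiplies $G$ and $V$ by $\theta$ and does not increase $\Gamma$.

Now $\log\Lambda^{(k)}$ has mean $n\theta I_k$ and variance $O(n\theta)$. Take $\lambda_k=e^{n\theta(I_k+\eta)}$ with $\eta>0$ small, except that $\lambda_1=1$ if $I_1=0$. By Chebyshev's inequality, the tail probabilities in Proposition 7 tend to zero, and so does $\varepsilon$ for fixed $L$. Apply that proposition and let $L\to\infty$. ∎

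### Proof of Theorem 3

When $K=1$, the potential is $F(S)=\alpha\log\sum_je^{S_j/\alpha}$. Condition (1) is then exactly (4) with $\beta=\infty$ and $\tau=0$. Section 3.3 gives the known bound $\mathcal R_n(M)\le\alpha^*(\log M)/(n+1)$ of [1].

Conversely, let $0<\alpha<\alpha^*$. Some witness with $Q=P$ has $G>\alpha I_1$, because otherwise Lemma 6 would imply (1). Choose $I_1<I'<G/\alpha$, and apply Lemma 8 with $\theta=(\log M)/(nI')$. This gives
$$\liminf\frac{n\mathcal R_n(M)}{\log M}\ge\frac G{I'}>\alpha.\qquad∎$$

### Proof of Theorem 2

**Lemma 9.** Let $a,h\in[0,1]$, let $Y$ be Bernoulli with mean $h$, and put $W=(a-Y)^2-(h-Y)^2$. For every $\beta>1$,
$$\mathbb E\,(1+W/\beta)^{1-2\beta}\le1.$$

*Proof.* By continuity, assume $0<h<1$, so that $W\in(-1,1]$. For $u\in[0,1]$, set
$$\phi_u(w)=\int_0^w(1+uv)^{-2/u}\,dv=\frac{1-(1+uw)^{1-2/u}}{2-u},$$
with $\phi_0(w)=(1-e^{-2w})/2$. We must show that $\mathbb E\phi_{1/\beta}(W)\ge0$. We check the endpoints $u=0$ and $u=1$, and then prove concavity in $u$.

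Since $W=(a-h)^2-2(a-h)(Y-h)$, Hoeffding's lemma gives $\mathbb Ee^{-2W}\le1$. Thus $\mathbb E\phi_0(W)\ge0$.

Let $W_0$ and $W_1$ be the values of $W$ at $Y=0$ and $Y=1$. Direct expansion gives
$$\mathbb E\phi_1(W)=1-\frac{1-h}{1+W_0}-\frac h{1+W_1}=\frac{(a-h)^2(a+h-1)^2}{(1+W_0)(1+W_1)}\ge0.$$

For concavity, write the integrand as $e^{g(u)}$, where $g(u)=-2\int_0^v(1+ux)^{-1}dx$. Then
$$g'=2\int_0^v\frac{x\,dx}{(1+ux)^2},\qquad g''=-4\int_0^v\frac{x^2\,dx}{(1+ux)^3}.$$
For $v<0$ we have $g''\ge0$, so $e^g$ is convex in $u$. For $0\le v\le1$, Cauchy–Schwarz gives $(g')^2\le-vg''\le-g''$, so $e^g$ is concave in $u$. The integral from $0$ to $w$ reverses sign when $w<0$. Hence $\phi_u(w)$ is concave in $u$ for every $w\in(-1,1]$. ∎

**Upper bound.** Fix $\beta>1$ and put $\alpha=\beta/(2\beta-1)$. For weights $w_j\propto e^{S_j/\alpha}$ summing to one, define
$$\Phi_y(h)=\sum_jw_j\Big(1+\frac{(a_j-y)^2-(h-y)^2}\beta\Big)^{1-2\beta}.$$
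The function $\Phi_0-\Phi_1$ is continuous and strictly increasing on $[0,1]$. It is nonpositive at $0$ and nonnegative at $1$. Predict its unique zero $h$.

Lemma 9 gives $(1-h)\Phi_0(h)+h\Phi_1(h)\le1$, so $\Phi_0(h)=\Phi_1(h)\le1$. Since $\Phi_y(h)$ is convex in $y$, we get $\Phi_y(h)\le1$ for all $y\in[0,1]$. This is (4) with $\tau=\sigma=0$. By (7),
$$n\,\mathcal R_n(M,\delta)\le\frac\beta{2\beta-1}\log M+\beta\log\frac1\delta.$$
If $\delta>1/M$, take $\beta=\frac12\big(1+\sqrt{\log M/\log(1/\delta)}\big)$. Otherwise let $\beta\downarrow1$.

**Lower bound.** Put $\psi(x,y)=(\sqrt x+\sqrt y)^2/2$ for $y\le x$, and $\psi(x,y)=x+y$ for $y\ge x$. Pass to a subsequence along which
$$\frac{(\log M,\ \log(1/\delta))}{\log(M/\delta)}\to(x,y).$$
It suffices to find witnesses with equal supports such that, as $\eta\downarrow0$,
$$I_1=(1+o(1))\,\eta x,\qquad I_0=(1+o(1))\,\eta y,\qquad G=(1+o(1))\,\eta\,\psi(x,y).$$
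Indeed, given $\epsilon\in(0,1)$, fix $\eta$ small and apply Lemma 8 with $\theta=(1-\epsilon)\log(M/\delta)/(\eta n)$.

*Case $y\le x$.* Let $Y$ be binary, and let $A=\frac12\pm a$ with a fair sign under both laws. Set
$$P(Y=1\mid A)=\tfrac12\pm a,\qquad Q(Y=1\mid A)=\tfrac12\pm a'.$$
Then $G=a^2$, $I_1=(2+o(1))a'^2$ and $I_0=(2+o(1))(a-a')^2$. Choose $a'=\sqrt{\eta x/2}$ and $a=a'+\sqrt{\eta y/2}$.

*Case $y>x$.* We use a second witness, supported on $\{0,1\}^2$. Under $P$, with probability $1-b^2$ let $A=Y$ be Bernoulli with mean $b$, and otherwise let $(A,Y)$ be uniform. Under $Q$, let $A$ and $Y$ be independent Bernoulli variables with mean $b^2$. Then
$$I_1=0,\qquad I_0=b+O(b^2),\qquad G=b+O(b^2).$$
Take $b=2\eta(y-x)$. Mix this witness equally with the first witness built for $(2x,2x)$, using distinct values of $U$. To first order, the mixture has $(I_1,I_0,G)=\eta(x,y,x+y)$. ∎

## 6. Heavy tails

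### 6.1 Two tools

Write $H^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$, and recall that $H^2\le D$.

**Lemma 10.** Fix a witness and a level $k$. Restrict $P$ to $(U,A,Y)$, where $A=A_{1:k}$, and put $P^\perp=P_{UA}P_{Y\mid U}$. Then $H^2(P,P^\perp)\le32(I_0+I_k)$.

*Proof.* Let $\bar Q=Q_{UA}Q_{Y\mid U}$ and $\eta=\sqrt{I_0}+\sqrt{I_k}$, so that $H(P,\bar Q)\le\eta$. The triangle inequality and data processing give
$$H(P^\perp,\bar Q)\le H(P_{UA},\bar Q_{UA})+H(\bar Q_UP_{Y\mid U},\bar Q_{UY})\le\eta+H(\bar Q_U,P_U)+H(P_{UY},\bar Q_{UY})\le3\eta.$$
Hence $H(P,P^\perp)\le4\eta$. ∎

For lower bounds we use the *sign witness*, which has $Q=P$ and parameters $\theta,\zeta\in(0,1]$ and $a,b>0$. With probability $1-\theta$, it has $U=A=Y=0$. Otherwise $U=1$, $A=\pm a$ and $Y=\pm b$, with fair signs of correlation $\zeta$.

Consider $L_q$ loss with $q>1$, and put $x=a/b$. Symmetry and convexity give $V=\theta b^q$. For $x\le1/2$,
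$$G=\theta b^q\Big[1-\frac{1+\zeta}2(1-x)^q-\frac{1-\zeta}2(1+x)^q\Big]=\theta b^q\big[q\zeta x+O(x^2)\big].$$
So there is $c_q\in(0,1/2]$ such that
$$x\le c_q\zeta\quad\Longrightarrow\quad G\ge\theta\zeta ab^{q-1}.\tag{10}$$

**Lemma 11.** Suppose that $x\le c_q\zeta$ and
$$\log M\ge\max\big\{4n\theta\zeta^2,\ 8\log(10/(\zeta x))\big\}.$$
On the dictionary of size $M$ built in Proposition 7, every estimator has excess risk at least $\frac12\theta\zeta ab^{q-1}$ under some $\mu_j$. This holds both in expectation and with probability greater than $1/2$.

*Proof.* We have $\Gamma=4$ and $\mathbb E\Lambda^{(1)}=(1+\theta\zeta^2)^n\le M^{1/4}$. Take $\lambda_1=M^{1/2}$ and $L=\lceil M^{1/4}\rceil$. Markov's inequality gives $\varepsilon\le3M^{-1/8}$, and also $\sqrt{\Gamma/L}\le2M^{-1/8}$. Since $M^{-1/8}\le\zeta x/10$, the claim follows from (9) and (10). ∎

### 6.2 Proof of Theorem 4

**Upper bound.** By Theorem 1 and Lemma 10, it suffices to show that $G(P)\le Ct^v$ whenever $P$ satisfies the moment conditions and $H^2(P,P^\perp)\le t$.

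Given $U$, draw $A'$ and $A''$ from $P_{A\mid U}$, independently of each other and of $(A,Y)$. Let $\pi$ be the law of $(A,A',Y)$, and let $\bar\pi$ be the law of $(A'',A',Y)$. Then $H^2(\pi,\bar\pi)\le t$. Define three functions of $(a,a',y)$:
$$\Delta=\ell(a',y)-\ell(a,y),\qquad S=\max(|a-y|,|a'-y|),$$
$$J=\frac{\ell(a,y)+\ell(a',y)}2-\ell\Big(\frac{a+a'}2,y\Big)\ge0.$$
Bound $V(P)$ by the risk of the randomized prediction $(A'+A'')/2$. Since $\int\Delta\,d\bar\pi=0$, this gives
$$G\le\int\Delta\,d(\pi-\bar\pi)-\int J\,d\bar\pi.$$

We have $|\Delta|\le\min(S^q,\,qS^{q-1}|a-a'|)$. We also have $J\ge cS^{q-2}|a-a'|^2$ when $S>0$. To see this, reduce by scaling and symmetry to $a-y=1$ and $a'-y=x\in[-1,1)$. The function $J/(1-x)^2$ is then positive and continuous, with limit $q(q-1)/8$ at $x=1$. Consequently, $\Delta^2\le C_qS^qJ$ for some $C_q\ge1$.

Fix $T>0$ and put $z=\sqrt\pi-\sqrt{\bar\pi}$. Where $|\Delta|\le T$,
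$$\Delta(\pi-\bar\pi)=2\Delta\sqrt{\bar\pi}\,z+\Delta z^2\le\frac{\Delta^2}T\bar\pi+2Tz^2.$$
Elsewhere, use $\Delta(\pi-\bar\pi)\le|\Delta|(\pi+\bar\pi)$. On the set $\{C_qS^q\le T\}$, we have both $|\Delta|\le T$ and $\Delta^2/T\le J$. Therefore
$$G\le2Tt+\int_{C_qS^q>T}\min\big(|\Delta|,\Delta^2/T\big)\,d(\pi+\bar\pi).\tag{11}$$

Under both laws, $\|S\|_s\le3$ and $\|a-a'\|_p\le2$. Hölder's inequality gives $\|\Delta\|_{1/\chi}\le C$.

* If $\chi\ge1/2$, the integrand in (11) is at most $|\Delta|^{1/\chi}T^{1-1/\chi}$. Take $T=t^{-\chi}$.
* If $\chi\le1/2$, Hölder's and Markov's inequalities bound the integral by $CT^{-1-(s/q)(1-2\chi)}$. Take $T=t^{-q/(s+2-2s/p)}$.

In both cases, $G\le Ct^v$.

Now drop the assumption on the dictionary. Clip $A$ to $[-b,b]$, where $b=t^{-1/s}$. This leaves $V$ unchanged and does not increase $H(P,P^\perp)$. It reduces $G$ by at most
$$\mathbb E\,(2|Y|)^q\mathbf 1\{|Y|>b\}\le Cb^{q-s}.$$
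Apply (11) to the clipped witness, with $T=C_q(2b)^q$. On $\{S>2b\}$ we have $|y|>b$ and $|\Delta|\le(2|y|)^q$. Thus
$$G\le C(b^qt+b^{q-s})\le Ct^{1-q/s}.$$

**Lower bound.** For $r\in(0,1]$, use the sign witness with $b=\theta^{-1/s}$, $a=c_q\theta^{-1/p}$, and
$$\theta=r,\ \ \zeta=1\quad\text{if }\chi\ge\tfrac12;\qquad\theta=r^{1/(1+2/s-2/p)},\ \ \zeta=\theta^{1/s-1/p}\quad\text{if }\chi<\tfrac12.$$
The moment conditions hold. In both cases,
$$x\le c_q\zeta,\qquad\theta\zeta^2=r,\qquad\zeta x\ge c_qr,\qquad\theta\zeta ab^{q-1}=c_qr^v.$$
With $r=(\log M)/(4n)$, Lemma 11 applies once $M\ge Cn^8$. Since $Q=P$, every $g_j(X)$ has the law of $A$ and so satisfies the moment condition.

For the deviation term, take $X=U$ and the two functions $\pm aU$. Let $\mu_\pm$ be the law of $(U,Y)$ when the sign of $A$ is fixed to $\pm$. For any predictor, the two excess risks average to at least $G$.

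The Hellinger affinity of $\mu_+$ and $\mu_-$ is $1-\theta+\theta\sqrt{1-\zeta^2}\ge1-r$. By Le Cam's inequality, $\sum\min(\mu_+^n,\mu_-^n)\ge\frac12(1-r)^{2n}$. So under one of the two laws, the excess risk is at least $G$ with probability at least $\frac14(1-r)^{2n}$. For $r=\log(1/\delta)/(16n)$, this probability is at least $\frac14\delta^{1/4}>\delta$. ∎

## 7. Proof of Theorem 5

**The chain.** Set $\epsilon_1=n^{-1/(2+\rho+4/s)}$ and $\epsilon_k=2^{1-k}\epsilon_1$. Stop at the first $K$ with $\epsilon_K\le1/n$. A node at depth $k$ is a tuple of elements from the first $k$ nets, and it carries the last element of the tuple. Then $\log M_k\le C\epsilon_k^{-\rho}$.

Impose the constraints $\mathbb E|Y|^s\le1$ and $\mathbb E(A_k-A_K)^2\le4\epsilon_k^2$. For any $g\in\mathcal G$, its net approximations form an admissible leaf $j$ with $R(g_j)\le R(g)+4/n$. We apply Theorem 1 to the best admissible leaf, so it remains to bound $G$.

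**Bounding the formula.** Put $\tilde A_k=A_k-\mathbb E_P[A_k\mid U]$ and $\varsigma=\|\tilde A_K\|_2$. Predicting $\mathbb E_P[A_K\mid U]$ gives
$$G\le2\,\mathbb E_P[Y\tilde A_K]-\varsigma^2.\tag{12}$$

Let $f=f(U,A_{1:k})$ satisfy $\mathbb E_P[f\mid U]=0$, $|f|\le4$ and $\|f\|_2\le\epsilon$. If $H^2(P,P^\perp)\le t$ at level $k$, then
$$|\mathbb E_P[Yf]|\le C\,\omega(\epsilon,t),\qquad\omega(\epsilon,t)=\min\big\{\epsilon^{1-2/s}t^{1/2},\ \epsilon\,t^{1/2-1/s},\ \epsilon\big\}.\tag{13}$$
To prove (13), note that under $P^\perp$ the function $f$ is orthogonal to every function of $Y$. Moreover, for any $\varphi$, Cauchy–Schwarz gives
$$|\mathbb E_P\varphi-\mathbb E_{P^\perp}\varphi|\le\sqrt t\,\big(\|\varphi\|_{L_2(P)}+\|\varphi\|_{L_2(P^\perp)}\big).$$
The three terms in $\omega$ arise as follows.

* Take $\varphi=Yf$, and use $\|Yf\|_2\le\|f\|_{2s/(s-2)}\le C\epsilon^{1-2/s}$ under both laws.
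* Take $\varphi=Yf\mathbf 1\{|Y|\le b\}$. This gives $|\mathbb E_P[Yf]|\le2b\epsilon\sqrt t+\epsilon b^{1-s/2}$. Choose $b=t^{-1/s}$.
* Use $|\mathbb E_P[Yf]|\le\|Y\|_2\|f\|_2\le\epsilon$.

By Lemma 10, at level $k$ we may take $t_k=C(\epsilon_k^{-\rho}/n+r_0)$. Here $r_0=\log(1/\delta)/n$, or $r_0=0$ for the expectation bound. Also,
$$\|\tilde A_1\|_2\le\varsigma+2\epsilon_1,\qquad\|\tilde A_k-\tilde A_{k-1}\|_2\le6\epsilon_k.$$
Telescoping in (12) and using (13), we get
$$G\le C(\varsigma+2\epsilon_1)^{1-2/s}t_1^{1/2}-\varsigma^2+C\sum_{k\ge2}\omega(\epsilon_k,t_k).$$

By Young's inequality and the identity $\epsilon_1^{-\rho}/n=\epsilon_1^{2+4/s}$, the first two terms sum to at most $C(\epsilon_1^2+r_0^{s/(s+2)})$.

The function $\omega$ is nonnegative and concave in $t$, hence subadditive in $t$. The part of the sum due to $r_0$ is at most
$$C\epsilon_1^{1-2/s}\sqrt{r_0}\le C\big(\epsilon_1^2+r_0^{s/(s+2)}\big).$$

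It remains to bound $\sum_k\omega(\epsilon_k,\epsilon_k^{-\rho}/n)$. Split the scales at $n^{-1/(2+\rho)}$ and $n^{-1/\rho}$. From coarse to fine, use the first, second and third terms of $\omega$. This gives three geometric sums, whose endpoint values are at most
$$\epsilon_1^2,\qquad n^{-(2-2/s)/(2+\rho)},\qquad n^{-1/\rho}.$$
Each sum is at most a constant times the largest of these values, unless its ratio equals one. That happens only for $\rho=2-4/s$ or $\rho=2s/(s-2)$, and it then costs a factor $K\le C\log n$. This proves the upper bounds.

**Lower bound.** Use the sign witness with $q=2$, $b=\theta^{-1/s}$ and $a=ca_0$, where $c=\min\{c_2,8^{-1/\rho}\}$ and $c_2$ is the constant in (10). Consider three choices of parameters.

| $\theta$ | $\zeta$ | $a_0$ | $\theta\zeta a_0b$ |
|---|---|---|---|
| $n^{-2/(2+\rho+4/s)}$ | $\theta^{1/s}$ | $1$ | $n^{-2/(2+\rho+4/s)}$ |
| $n^{-2/(2+\rho)}$ | $1$ | $1$ | $n^{-(2-2/s)/(2+\rho)}$ |
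| $1$ | $1$ | $n^{-1/\rho}$ | $n^{-1/\rho}$ |

In each row, $a/b\le c_2\zeta$, and $n\theta\zeta^2=(a_0\sqrt\theta)^{-\rho}$ is a positive power of $n$. Set $M=\lceil\exp(4n\theta\zeta^2)\rceil$. For large $n$, Lemma 11 applies and $\log M\le(a\sqrt\theta)^{-\rho}$.

Since $Q=P$, all the laws $\mu_j$ have the same design, and every dictionary element has $L_2$ norm $a\sqrt\theta$. For $\epsilon\ge a\sqrt\theta$, the zero function is an $\epsilon$-net. For smaller $\epsilon$, the dictionary itself is a net with $\log M\le\epsilon^{-\rho}$. The entropy condition therefore holds. Lemma 11, applied to the row with the largest final entry, gives the lower bound $cn^{-v}$. ∎
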